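\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Proj}{\mathrm{Proj}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\hG}{\hat G}
\newcommand{\hF}{\hat F}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}

\begin{document}
\title{On the projective Lichnerowicz--Obata conjecture\\ for Finsler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\footnotetext{\emph{Keywords}: projective transformation, Lichnerowicz--Obata conjecture, Douglas metric.\\
\emph{Mathematics Subject Classification}: 53C60, 53B40, 53A20.}

\begin{abstract}
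We prove the projective Lichnerowicz--Obata conjecture for all Finsler metrics on closed manifolds. A connected group of projective transformations acts by isometries of a Finsler metric with the same geodesics, unless these geodesics are those of a spherical space form. For metrics which are not of Douglas type, the full projective group is compact.
\end{abstract}

\section{Introduction}

Two Finsler metrics are {\it projectively equivalent} if they have the same geodesics as oriented unparametrized curves. A diffeomorphism $f$ of a Finsler manifold $(M,F)$ is a {\it projective transformation} if $f^*F$ is projectively equivalent to $F$. These maps form a group $\Proj(M,F)$, which we endow with the $C^\infty$ topology. The basic example is the round sphere $S^n$ with the maps
\begin{equation}\label{beltrami}
x\mapsto \frac{Ax}{|Ax|},\qquad A\in SL(n+1,\RR).
\end{equation}

The projective Lichnerowicz--Obata conjecture says that this example is exceptional. Matveev proved it for Riemannian metrics: a connected Lie group of projective transformations of a complete Riemannian manifold acts affinely, unless the curvature is a positive constant (\cite{Ma1}). On a closed manifold such an affine action is isometric. Disconnected groups were later treated in \cite{Ze} and \cite{Ma3}.

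Matveev also proved the conjecture for Randers metrics $F=\alpha+\beta$ on closed manifolds. Either the identity component of $\Proj(M,F)$ preserves $F-\theta$ for a closed $1$-form $\theta$, or $\beta$ is closed and $\alpha$ has constant positive curvature (\cite{Ma2}). There are further results on special projective vector fields and special classes of metrics, for instance in \cite{LBRA}. To our knowledge the case of a general Finsler metric has remained open.

The conformal analogue was settled in \cite{MRTZ} by averaging $F$ to a Riemannian metric, but this averaging does not preserve geodesics. Moreover, the Riemannian proofs use that the metrics with given geodesics form a finite-dimensional family. For Finsler metrics the family can be infinite-dimensional, as in Hilbert's fourth problem.

Our approach comes from the construction of Einstein metrics $F=\alpha\phi(b^2,\beta/\alpha)$ by Shen and Yu (\cite{SY}). They make $F$ projectively equivalent to $\alpha$ by means of the {\it linear} equation
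\begin{equation}\label{SY1}
\phi_{22}=2(\phi_1-s\phi_{12}),
\end{equation}
and then reduce the Einstein condition to an {\it ordinary} differential equation along geodesics,
\begin{equation}\label{SY2}
w''=\sigma w^{-3},\qquad w=1/\sqrt{\phi}.
\end{equation}
An equation of this kind for projectively related Einstein metrics appears already in \cite{Sh2}. We apply both principles to the pair $F$, $f^*F$, with no assumption on the curvature. By linearity, $F+f^*F$ has the same geodesics as $F$. The analogue of (\ref{SY2}) controls the Jacobian of $f$.

Throughout the paper, $M$ is a closed connected manifold of dimension $n\geq2$. Finsler metrics are $C^\infty$ on $TM\setminus\{0\}$ and strongly convex, and they need not be reversible. We say that $F$ is {\it of spherical type} if it is projectively equivalent to a Riemannian metric of constant curvature $1$.

\begin{thm}\label{main1}
For every Finsler metric $F$ on $M$, at least one of the following holds.
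\begin{enumerate}
\item[(a)] There is a Finsler metric $F_0$, projectively equivalent to $F$, such that every connected Lie group acting smoothly on $(M,F)$ by projective transformations acts by isometries of $F_0$. If $F$ is reversible, then so is $F_0$.
\item[(b)] $F$ is of spherical type.
\end{enumerate}
\end{thm}

In contrast to the Riemannian and Randers cases, one cannot take $F_0=F$ or $F_0=F-\theta$, and the action need not be affine for $F$. See Section \ref{secexample}. In two cases we can treat the full group.

\begin{thm}\label{main2}
Suppose that
\begin{enumerate}
\item[(i)] $F$ is not a Douglas metric, or
\item[(ii)] $F$ has positive Ricci curvature and is not of spherical type.
\end{enumerate}
Then $\Proj(M,F)$ is compact, and it acts by isometries of a Finsler metric projectively equivalent to $F$.
\end{thm}

The action of $SL(n,\mathbb Z)$ on a flat torus shows that the full group can be noncompact for other metrics. We do not classify such metrics, but the next theorem shows what noncompactness requires. Here $\Vol$ is the Holmes--Thompson volume of $M$.

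\begin{thm}\label{main3}
If $F$ is not of spherical type, then for every $\Lambda>0$ the set
$$\{f\in\Proj(M,F):\ \Vol(F+f^*F)\leq\Lambda\}$$
is compact.
\end{thm}

The number $\Vol(F+f^*F)$ is comparable to the volume of the graph of $f$. The idea of controlling automorphisms by their graphs is due to Fujiki and Lieberman in K\"ahler geometry (\cite{Fu}, \cite{Li}). The use of a divergent sequence of automorphisms to make an invariant curvature vanish is also classical; for the projective case see \cite{NO} and \cite{Ze}.

\section{Preliminaries}

We refer to \cite{BCS} and \cite{Sh1} for the standard facts used below. Fix a Riemannian metric $\alpha$ on $M$, with volume density $dV=\sigma(x)dx$. Norms $|\cdot|$ and balls $B(x,r)$ refer to $\alpha$. The letters $C,c$ denote positive constants which do not depend on the projective transformation under consideration.

Fix also $r_1>0$ smaller than the injectivity radius of $F$. Thus geodesic segments of $F$-length at most $r_1$ are minimizing and free of conjugate points, and each $\exp_x$ is a homeomorphism from $\{y\in T_xM: F(y)<r_1\}$ onto its image.

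\begin{lem}\label{linear}
The sum of two Finsler metrics projectively equivalent to $F$ is a Finsler metric projectively equivalent to $F$. Every compact subgroup $H\subset\Proj(M,F)$ preserves such a metric, which is reversible if $F$ is.
\end{lem}
\begin{proof}
A smooth positive function $\bar F$ on $TM\setminus\{0\}$, positively homogeneous of degree one, is a Finsler metric exactly when $(\bar F_{y^iy^j})$ is positive semi-definite with kernel $\RR y$. It is projectively equivalent to $F$ exactly when the geodesics of $F$ solve the Euler--Lagrange equation of $\bar F$, which is linear in $\bar F$. Both conditions pass to sums and to the Haar average $\int_H f^*F$.
\end{proof}

The geodesics of a spray are the solutions of $\ddot x^i+2G^i(x,\dot x)=0$. Two sprays have the same oriented geodesics if and only if $\bar G^i=G^i+Py^i$, where $P$ is positively homogeneous of degree one. Their curvatures are then related by
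\begin{equation}\label{change}
\bar R_y\equiv R_y+\Xi\,\mathrm{id}\pmod{y},\qquad \overline{\Ric}=\Ric+(n-1)\Xi,\qquad \Xi:=P^2-P_{|m}y^m.
\end{equation}
For the Riemann curvature of $F$, put
$$Q(y):=\mathrm{tr}(R_y^2)-\frac{\Ric(y)^2}{n-1},\qquad Q(0):=0.$$
This function is continuous and positively homogeneous of degree four. Since $R_y(y)=0$, it depends only on the trace-free part of the map induced by $R_y$ on $T_xM/\RR y$. By (\ref{change}), $Q$ is invariant under $\Proj(M,F)$. Since $R_y$ is self-adjoint for the fundamental tensor $g_y$, we have $Q\equiv0$ if and only if $F$ is of scalar flag curvature.

Let $\tau=\ln(\sqrt{\det g_{ij}}/\sigma)$ be the distortion of $F$, and let
$$S=\tau_{|m}y^m=\frac{\partial G^m}{\partial y^m}-y^m\frac{\partial\ln\sigma}{\partial x^m}$$
be the S-curvature. As in \cite{Sh1}, we consider the spray
$$\hG^i:=G^i-\frac{S}{n+1}\,y^i.$$
It depends only on $dV$ and on the projective class of $F$. The function
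$$\hF:=e^{-2\tau/(n+1)}F$$
is constant along $\hG$-geodesics, because along them $\dot\tau=S$ and $\dot F=2SF/(n+1)$. As $c|y|\leq\hF(y)\leq C|y|$, the spray $\hG$ is complete. We write its Ricci curvature as $(n-1)\rho(y)$.

For $f\in\Proj(M,F)$, define a positive function $u$ and an exact $1$-form $P$ by
$$f^*dV=u^{-(n+1)}dV,\qquad P:=-\frac{du}{u}.$$
The spray $f^*\hG$ is the one attached to the density $f^*dV$ and the same projective class. Hence $f^*\hG^i=\hG^i+P(y)y^i$. In local coordinates, this identity and (\ref{change}) read
\begin{align}
\frac{\partial^2f^i}{\partial x^j\partial x^l}y^jy^l&=2\frac{\partial f^i}{\partial x^j}\big\{\hG^j(x,y)+P(y)y^j\big\}-2\hG^i\big(f(x),df(y)\big),\label{pde1}\\
\frac{\partial P_j}{\partial x^l}y^jy^l&=2P_j\hG^j(x,y)+P(y)^2+\rho(y)-\rho\big(df(y)\big).\label{pde2}
\end{align}
Let $\gamma$ be a $\hG$-geodesic, and put $z=f\circ\gamma$ and $w=u\circ\gamma$. Then
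\begin{equation}\label{ode}
\ddot z^i+2\hG^i(z,\dot z)=-2\frac{\dot w}{w}\dot z^i,\qquad \ddot w+\rho(\dot\gamma)w=\rho(\dot z)w.
\end{equation}
The first equation gives
\begin{equation}\label{integral}
u^2\,\hF\big(df(\dot\gamma)\big)=\mbox{constant along }\gamma.
\end{equation}
So $\rho(\dot z)w$ is a bounded multiple of $w^{-3}$, and the second equation is the general form of (\ref{SY2}).

The {\it Douglas tensor} is $D^i_{jlm}=\partial^3\hG^i/\partial y^j\partial y^l\partial y^m$. It is homogeneous of degree $-1$ in $y$ and invariant under $\Proj(M,F)$. The metric $F$ is a {\it Douglas metric} if $D=0$, that is, if $\hG^i$ is quadratic in $y$.

\begin{lem}\label{local}
Let $f_k\in\Proj(M,F)$, and suppose that $|df_k|$ is uniformly bounded on an open set $U$.
\begin{enumerate}
\item[(a)] The $f_k$ are bounded in $C^2$ on compact subsets of $U$.
\item[(b)] If $F$ is a Douglas metric, or if $|(df_k)^{-1}|$ is uniformly bounded on $U$, then a subsequence converges in $C^\infty$ on compact subsets of $U$.
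\end{enumerate}
In particular, a subset of $\Proj(M,F)$ on which $|df|$ and $|(df)^{-1}|$ are uniformly bounded over $M$ is relatively compact.
\end{lem}
\begin{proof}
Given a compact subset of $U$, there is $\varepsilon>0$ such that every $\hG$-geodesic starting in it with $|\dot\gamma(0)|=1$ stays in $U$ for $|t|\leq\varepsilon$. By (\ref{pde2}), $p=P_k(\dot\gamma)$ satisfies $|\dot p-p^2|\leq C$ on $[-\varepsilon,\varepsilon]$. If $|p(0)|$ were too large, $p$ would blow up within this interval. So $P_k$ is locally uniformly bounded, and (\ref{pde1}) gives (a).

The matrix $\partial P_j/\partial x^l$ is symmetric. By polarization, (\ref{pde1}) and (\ref{pde2}) therefore express all first derivatives of $(f,df,P)$ as functions of $(x,f,df,P)$. These functions are smooth where $df$ is invertible, and everywhere if $\hG$ is quadratic. Repeated differentiation bounds all derivatives, which proves (b).

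For the last assertion, apply (b) to $f_k$ and $f_k^{-1}$. The limit is a diffeomorphism satisfying (\ref{pde1}), so it is projective.
\end{proof}

\begin{lem}\label{spread}
Suppose that $f_k\in\Proj(M,F)$ converge in $C^\infty$ near a point $x$ to a local diffeomorphism. Then $\{f_k\}$ is relatively compact in $\Proj(M,F)$.
\end{lem}
\begin{proof}
By the Hopf--Rinow theorem there is $T$ such that the $\hG$-geodesics $\gamma:[0,T]\to M$ with $\gamma(0)=x$ and $|\dot\gamma(0)|=1$ cover $M$. For each of them, (\ref{ode}) has the solution $(z,w)=(\gamma,1)$. The initial data of the solution $(f\circ\gamma,u\circ\gamma)$ depend continuously on the $2$-jet of $f$ at $x$. So for any $\varepsilon>0$ there is a neighborhood $\mathcal N$ of the $2$-jet of the identity at $x$, such that every $f\in\Proj(M,F)$ with $2$-jet in $\mathcal N$ satisfies
$$\mathrm{dist}(f,\mathrm{id})<\varepsilon,\qquad \tfrac12<u<2\qquad\mbox{on }M.$$

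Choose $\varepsilon$ so small that balls of radius $2\varepsilon$ have $F$-diameter less than $r_1$. A geodesic segment of $\alpha$-length $\varepsilon$ is mapped by $f$ to a geodesic segment in such a ball, which must have $F$-length less than $r_1$. By (\ref{integral}), the ratio $|df(\dot\gamma)|/|\dot\gamma|$ varies along the segment by at most a fixed factor. Hence $|df|\leq C$ on $M$. Since $u<2$, also $|(df)^{-1}|\leq C$. By Lemma \ref{local}, these maps $f$ form a relatively compact set. For a fixed large $l$, this set contains $f_l^{-1}f_k$ for all $k\geq l$.
\end{proof}

\section{Finsler Metrics of Non-Douglas Type}

We first show that a nonzero Douglas tensor prevents contraction in every direction.

\begin{lem}\label{douglas}
Suppose that $D$ does not vanish identically on $T_xM\setminus\{0\}$. Then there are a neighborhood $U$ of $x$ and $c>0$ such that $|df(y)|\geq c|y|$ for all $y\in TU$ and all $f\in\Proj(M,F)$.
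\end{lem}
\begin{proof}
Otherwise there are $x_k\to x$ and $f_k$ such that the smallest singular value $\varepsilon_k$ of $L_k:=df_k(x_k)$ tends to $0$. Choose unit vectors $e_k$ with $|L_ke_k|=\varepsilon_k$. Passing to a subsequence, we may assume that $f_k(x_k)$ converges and, in local orthonormal frames, that $e_k\to e$ and $L_k/|L_k|\to L\neq0$.

Regard $D(x,y)$ as a vector-valued trilinear form. Its invariance means
$$D(x_k,y)=L_k^{-1}\,D\big(f_k(x_k),L_ky\big)(L_k\,\cdot\,,L_k\,\cdot\,,L_k\,\cdot\,).$$
Differentiate twice with respect to $y$ in the direction $e_k$. The second $y$-derivatives of $D$ are homogeneous of degree $-3$, and $M$ is compact. Therefore
$$\big|\partial_{e_k}^2D(x_k,y)\big|\leq C\,\varepsilon_k^{-1}\,\varepsilon_k^2\,\frac{|L_k|^3}{|L_ky|^3}.$$
The right side tends to $0$ if $y\notin\ker L$. By continuity, $\partial_e^2D(x,y)=0$ for all $y\neq0$. So for $y\notin\RR e$, the function $t\mapsto D(x,y+te)$ is affine on $\RR$. It tends to $0$ as $t\to\infty$, since $D$ has degree $-1$. Thus $D(x,\cdot)=0$, a contradiction.
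\end{proof}

\begin{prop}\label{nonD}
If $F$ is not a Douglas metric, then $\Proj(M,F)$ is compact.
\end{prop}
\begin{proof}
Take $x,U,c$ as in Lemma \ref{douglas}, and $r>0$ with $B(x,3r)\subset U$. Let $f_k$ be any sequence in $\Proj(M,F)$. Since $\int_M|\det df_k|\,dV=\int_MdV$, there are points $x_k\in B(x,r)$ with $|\det df_k(x_k)|\leq C$. We may assume that $p_k:=f_k(x_k)\to p$.

Let $h_k=f_k^{-1}$. A curve of length less than $cr$ starting at $p_k$ is mapped by $h_k$ to a curve which has length less than $r$ as long as it stays in $U$. So the image never leaves $U$, and $|dh_k|\leq1/c$ on $B(p_k,cr)$. By Lemma \ref{local}(a), the $h_k$ are bounded in $C^2$ near $p$. Since $|\det dh_k(p_k)|\geq1/C$, the inverses $(dh_k)^{-1}$ are uniformly bounded on a smaller neighborhood of $p$. By Lemma \ref{local}(b), a subsequence of $h_k$ converges there to a local diffeomorphism. By Lemma \ref{spread}, a further subsequence of $h_k$, and hence of $f_k$, converges in $\Proj(M,F)$.
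\end{proof}

\section{Deformations of $F$}

For $f\in\Proj(M,F)$ we consider the metrics
$$F_f:=F+f^*F,\qquad \alpha_f:=\sqrt{\alpha^2+(f^*\alpha)^2}.$$
The first is projectively equivalent to $F$ by Lemma \ref{linear}. The second is the Riemannian metric of the graph of $f$. If $\lambda^{-1}\alpha\leq F\leq\lambda\alpha$, then
\begin{equation}\label{compare}
\lambda^{-1}\alpha_f\leq F_f\leq2\lambda\,\alpha_f.
\end{equation}

Up to a constant depending on $n$, $\Vol(F)$ is the symplectic volume of the set $\{\xi\in T^*M:\xi\leq F\}$. It is therefore monotone in $F$ and homogeneous of degree $n$. For a Riemannian metric it is the usual volume.

Let $SM$ be the bundle of rays in $TM$, and let $\omega=F_{y^i}dx^i$ be the Hilbert form on $SM$. Then $\Vol(F)$ is a fixed multiple of $\int_{SM}\omega\wedge(d\omega)^{n-1}$. The kernel of $d\omega$ is spanned by the geodesic vector field $X$.

\begin{lem}\label{volume}
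Let $f_t$ be a smooth isotopy of projective transformations with $f_0=\mathrm{id}$. Then $\Vol(F+f_t^*F)=2^n\Vol(F)$ for all $t$.
\end{lem}
\begin{proof}
The Hilbert form $\omega_t$ of $f_t^*F$ is the pull-back of $\omega$ by the lift of $f_t$ to $SM$. So there are vector fields $V_t$ on $SM$ with
$$\dot\omega_t=\mathcal L_{V_t}\omega_t=d\big(\omega_t(V_t)\big)+\iota_{V_t}d\omega_t.$$
The Hilbert form of $F+f_t^*F$ is $\eta_t=\omega+\omega_t$. By Stokes' theorem,
$$\frac{d}{dt}\int_{SM}\eta_t\wedge(d\eta_t)^{n-1}=n\int_{SM}\dot\omega_t\wedge(d\eta_t)^{n-1}=n\int_{SM}(\iota_{V_t}d\omega_t)\wedge(d\eta_t)^{n-1}.$$
The metrics $F$ and $f_t^*F$ have the same oriented geodesics, so $\iota_Xd\omega=\iota_Xd\omega_t=0$. The last integrand is thus a form of top degree annihilated by the nowhere vanishing field $X$. Hence it is zero.
\end{proof}

To pass from volume to diameter, we use the following case of a theorem of Greene and Petersen.

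\begin{thm}[\cite{GP}]\label{GP}
Given $n$, $\kappa\geq1$ and $r_0>0$, there is $v_0>0$ with the following property. Suppose that in a closed Riemannian $n$-manifold every ball of radius $r\leq r_0$ is contractible inside the concentric ball of radius $\kappa r$. Then every ball of radius $r_0$ has volume at least $v_0$.
\end{thm}

\begin{lem}\label{diameter}
For every $\Lambda$ there is $\Lambda'$ such that each $f\in\Proj(M,F)$ with $\Vol(F_f)\leq\Lambda$ satisfies
\begin{equation}\label{bounds}
\int_M|df|\,dV\leq\Lambda',\qquad \diam(M,\alpha_f)\leq\Lambda'.
\end{equation}
\end{lem}
\begin{proof}
By (\ref{compare}), $\Vol(\alpha_f)\leq\lambda^n\Lambda$. The volume density of $\alpha_f$ is at least $|df|\,dV$, which gives the first bound.

Let $B^+$ be the open forward $F_f$-ball with center $x$ and radius $r\leq r_1$. Each of its points is reached from $x$ by a minimizing $F_f$-geodesic lying in $B^+$. This curve is also an $F$-geodesic, and its $F$-length is less than $r_1$ because $F\leq F_f$. So $B^+$ is the image of a star-shaped subset of $\{F<r_1\}$ under the exponential map of $F$ at $x$. In particular $B^+$ is contractible.

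By (\ref{compare}), Theorem \ref{GP} now applies to $\alpha_f$ with $\kappa=2\lambda^2$ and $r_0=r_1/(2\lambda)$. These numbers do not depend on $f$. So $(M,\alpha_f)$ contains at most $\lambda^n\Lambda/v_0$ disjoint balls of radius $r_0$, and this bounds its diameter.
\end{proof}

\section{Finsler Metrics of Douglas Type}

This section is devoted to the following statement.

\begin{prop}\label{key}
Let $F$ be a Douglas metric which is not of spherical type. Then for each $\Lambda'$, the set of all $f\in\Proj(M,F)$ satisfying (\ref{bounds}) is relatively compact.
\end{prop}

For a Douglas metric, $\hG$ is the spray of a torsion-free connection $\nabla$ on $M$ with $\nabla dV=0$. Its Ricci tensor is symmetric, and we regard $\rho$ as a symmetric bilinear form. For $f\in\Proj(M,F)$, equations (\ref{pde1}) and (\ref{pde2}) become
\begin{equation}\label{hess}
(f^*\nabla)_yw=\nabla_yw+P(y)w+P(w)y,\qquad \nabla^2u=(f^*\rho-\rho)u.
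\end{equation}

We use Thomas's connection (see \cite{BEG}) on the bundle $\T=\RR\oplus TM$,
$$\nabla^{\T}_y(a,w):=\big(da(y)-\rho(y,w),\ \nabla_yw+ay\big).$$
Its curvature is $R^{\T}(y,z)(a,w)=\big(-Y(y,z,w),\,W(y,z)w\big)$, where
\begin{align*}
Y(y,z,w)&=(\nabla_y\rho)(z,w)-(\nabla_z\rho)(y,w),\\
W(y,z)w&=R^\nabla(y,z)w-\rho(z,w)y+\rho(y,w)z.
\end{align*}
By Weyl's theorem, $\nabla$ is locally projectively flat if and only if $W=0$ and $Y=0$. If $n=2$, then $W=0$ automatically (\cite{NS}, Chapter I).

Lift $f$ to the bundle map $\Phi:\T_x\to\T_{f(x)}$ given by
$$\Phi(a,w):=\big(ua+du(w),\ u\,df(w)\big).$$
With the norm $\sqrt{a^2+|w|^2}$ on $\T$, we have $|\det\Phi|=1$. Moreover $\Phi$ preserves $\nabla^{\T}$. Indeed, by (\ref{hess}) the covariant derivative of $\Phi(a,w)$ in the direction $df(y)$ equals
$$\Big(u\{da(y)-\rho(y,w)\}+du(\nabla_yw+ay),\ \ u\,df(\nabla_yw+ay)\Big)=\Phi\nabla^{\T}_y(a,w).$$
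Parallel transport along a curve of $\alpha$-length $\ell$ has norm at most $e^{C\ell}$. Applying this to a curve and to its image under $f$, we get
\begin{equation}\label{harnack}
\max_M|\Phi|\leq e^{2C\,\diam(M,\alpha_f)}\min_M|\Phi|.
\end{equation}

Now let $f_k$ satisfy (\ref{bounds}), and put $m_k:=\max_M|\Phi_k|$. Suppose first that $m_k$ is bounded along a subsequence. Then so is $\max|\Phi_k^{-1}|$. Since $\Phi_k$ is block triangular with diagonal blocks $u_k$ and $u_kdf_k$, both $|df_k|$ and $|(df_k)^{-1}|$ are bounded. Lemma \ref{local} then gives a convergent subsequence.

For the rest of this section we assume that $m_k\to\infty$. We shall show that $F$ is of spherical type, which proves Proposition \ref{key}.

Put $v_k:=u_k/m_k$. By the definition of $m_k$ and by (\ref{harnack}), everywhere on $M$ we have
\begin{equation}\label{vk}
\max\{v_k,\ |dv_k|,\ v_k|df_k|\}\leq1,\qquad v_k+|dv_k|+v_k|df_k|\geq c.
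\end{equation}
After passing to a subsequence, $v_k$ converges uniformly to a Lipschitz function $v\geq0$. Let $\Omega:=\{v>0\}$.

\begin{lem}\label{dense}
$\Omega$ is dense in $M$, and $\Omega\neq M$.
\end{lem}
\begin{proof}
The mean value of $u_k^{-(n+1)}$ is $1$. So $\min v_k\leq1/m_k$, and $v$ has a zero.

Suppose that $v$ vanishes on a ball. Let $\chi\geq0$ be a nonzero smooth function supported in this ball. By (\ref{hess}) and (\ref{vk}), the Laplacian of $\alpha$ satisfies
$$|\Delta v_k|\leq C\big(v_k+|dv_k|+v_k|df_k|^2\big)\leq C\big(2+|df_k|\big).$$
By (\ref{bounds}), $\Delta v_k$ is bounded in $L^1$. Since $v_k\to0$ uniformly on the ball,
$$\int_M\chi|dv_k|^2dV=-\int_Mv_k\big\{\chi\Delta v_k+\langle d\chi,dv_k\rangle\big\}dV\to0.$$
For the same reasons, $\int_M\chi v_k(1+|df_k|)\,dV\to0$. This contradicts the lower bound in (\ref{vk}).
\end{proof}

By (\ref{vk}), $|df_k|$ is locally uniformly bounded on $\Omega$. By Lemma \ref{local}(b), we may assume that $f_k$ converges in $C^\infty$, on compact subsets of $\Omega$, to a map $f_\infty:\Omega\to M$. By (\ref{hess}), $v_k\to v$ in the same sense. Hence $\Phi_k/m_k$ converges over $\Omega$ to
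$$\Psi(a,w)=\big(va+dv(w),\ v\,df_\infty(w)\big).$$
The map $\Psi$ takes parallel sections along a curve $\gamma$ in $\Omega$ to parallel sections along $f_\infty\circ\gamma$. Also $v|df_\infty|\leq1$. Finally $\det df_\infty=0$, because $u_k\to\infty$ on $\Omega$.

\begin{lem}\label{collapse}
For every $x\in\Omega$ there is a $\hG$-geodesic $\gamma:[0,T]\to M$ with $\gamma(0)=x$, such that $\gamma([0,T))\subset\Omega$, $v(\gamma(T))=0$, and $f_\infty\circ\gamma$ is constant on $[0,T)$.
\end{lem}
\begin{proof}
Take a geodesic from $x$ to a zero of $v$, and stop it at the first zero. By (\ref{integral}), $v^2\hF(df_\infty(\dot\gamma))$ is constant on $[0,T)$. Since $v|df_\infty|\leq1$, this constant is at most $Cv(\gamma(t))$ for all $t<T$. So it is zero.
\end{proof}

\begin{lem}\label{flat}
The connection $\nabla^{\T}$ is flat.
\end{lem}
\begin{proof}
(1) Let $n=2$. Since $W=0$ and $\Phi_k$ preserves $R^{\T}$, we have $f_k^*Y=Y$. So $Y=f_\infty^*Y$ on $\Omega$. The right side vanishes, because $Y$ is skew in its first two arguments and $df_\infty$ has rank at most one. By Lemma \ref{dense}, $Y=0$ on $M$.

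(2) Let $n\geq3$. The invariance of $Q$ gives $Q\circ df_\infty=Q$ over $\Omega$. Take $x\in\Omega$, $w\in T_xM$, and $\gamma$ as in Lemma \ref{collapse}. Let $(a(t),w(t))$ be the parallel section of $\T$ along $\gamma$ with initial value $(0,w)$. It is bounded on $[0,T]$. For $t<T$, its image under $\Psi$ is parallel along a constant curve, and hence is constant. The second component of this image gives
$$v(x)\,df_\infty(w)=v(\gamma(t))\,df_\infty(w(t)).$$
Applying $Q$, we obtain
$$v(x)^4Q(w)=v(\gamma(t))^4Q(w(t))\to0\qquad\mbox{as }t\to T.$$
So $Q=0$ over $\Omega$, and over $M$ by Lemma \ref{dense}. Thus $F$ is a Douglas metric of scalar flag curvature. In dimension $n\geq3$ such a metric is locally projectively flat, by Douglas's theorem (\cite{Sh1}, Chapter 13). Hence $W=0$ and $Y=0$.
\end{proof}

Let $\tilde M$ be the universal cover of $M$, with the lifted metric, which is complete. Parallel transport identifies all fibers of $\T$ over $\tilde M$ with $\RR^{n+1}$. The section $(1,0)$ then becomes a map $\delta:\tilde M\to\RR^{n+1}\setminus\{0\}$. We have $d\delta(y)=(0,y)$, and $\ddot\delta=-\rho(\dot\gamma)\delta$ along each $\hG$-geodesic $\gamma$. So the ray $[\delta]=\RR_+\delta$ defines a local diffeomorphism
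$$[\delta]:\tilde M\to S^n$$
which maps geodesics into great circles. By the {\it angle} of a geodesic segment we mean the spherical length of its image curve.

\begin{lem}\label{angle}
Some geodesic segment in $\tilde M$ has angle $\pi$.
\end{lem}
\begin{proof}
Suppose not. Then all segments have angle less than $\pi$. Any two points of $\tilde M$ are joined by a segment, so the open cone $\K:=\RR_+\delta(\tilde M)$ is convex. It does not contain $0$.

Let $\tilde\gamma$ be a lift of a geodesic $\gamma$ as in Lemma \ref{collapse}. Choose lifts $\tilde f_k$ such that $\tilde f_k(\tilde\gamma(0))$ converges to a point $p$. Then $\tilde f_k(\tilde\gamma(t))\to p$ for every $t<T$. Since $\Phi_k$ preserves the connection, its lift is a constant matrix $A_k$, and
$$A_k\delta=u_k\cdot\delta\circ\tilde f_k.$$
In particular $A_k\K=\K$. The matrices $A_k/m_k$ converge to the matrix $A$ of $\Psi$ at $\tilde\gamma(0)$. Therefore $A\K\subset\overline{\K}$, and
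$$A\delta(\tilde\gamma(t))=v(\gamma(t))\,\delta(p)$$
for $t<T$. By continuity, $A\delta(\tilde\gamma(T))=0$.

For small $\varepsilon>0$ the vector $\delta(\tilde\gamma(T))-\varepsilon\delta(\tilde\gamma(0))$ lies in $\K$. Its image under $A$ is a negative multiple of $\delta(p)$, so $-\delta(p)\in\overline{\K}$. As $\K$ is an open convex cone, it follows that $0\in\K+\overline{\K}\subset\K$, a contradiction.
\end{proof}

\begin{lem}\label{sphere}
$F$ is of spherical type.
\end{lem}
\begin{proof}
Let $q\in\tilde M$ be the initial point of a segment of angle $\pi$. For an $F$-unit vector $y$ at $q$, let $\vartheta(y,t)$ be the angle of the geodesic segment with initial vector $y$ and $F$-length $t$. This function is smooth, and $\partial\vartheta/\partial t>0$. So the set $E$ of those $y$ for which $\vartheta(y,\ell)=\pi$ has a solution $\ell=\ell(y)$ is open and nonempty, and $\ell$ is smooth on $E$.

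The endpoint $\exp_q(\ell(y)y)$ lies in the discrete set $[\delta]^{-1}(-[\delta](q))$. Hence it is constant on each component of $E$. By the first variation formula, $\ell$ is constant on each component as well. The equation $\vartheta(y,\ell)=\pi$ then extends to the closure of the component. Since the indicatrix is connected, the component is the whole indicatrix.

Thus all geodesics from $q$ meet at one point after the same length $\ell$, and none of them minimizes beyond this point. By the Hopf--Rinow theorem, $\tilde M$ is compact. So $[\delta]$ is a covering of $S^n$, and hence a diffeomorphism.

The deck group is finite. It acts linearly on $\RR^{n+1}$, and $\delta$ is equivariant. Choose an invariant inner product on $\RR^{n+1}$. The corresponding round metric descends to $M$ and has the same oriented geodesics as $F$.
\end{proof}

\section{Proofs of Theorems \ref{main1}--\ref{main3}}

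\begin{proof}[Proof of Theorem \ref{main3}]
The set in question is closed. It is relatively compact by Proposition \ref{nonD} if $F$ is not a Douglas metric, and by Lemma \ref{diameter} and Proposition \ref{key} otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Suppose that $F$ is not of spherical type. Let $\Gamma$ be the group of all maps joined to the identity by a smooth isotopy of projective transformations. It contains the image of every connected Lie group which acts smoothly and projectively. By Lemma \ref{volume} and Theorem \ref{main3}, the closure of $\Gamma$ is a compact subgroup of $\Proj(M,F)$. Lemma \ref{linear} gives the metric $F_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Lemma \ref{linear}, it suffices to prove compactness. Case (i) is Proposition \ref{nonD}. In case (ii) we may therefore assume that $F$ is a Douglas metric. By Proposition \ref{key}, we only have to verify (\ref{bounds}) for all $f\in\Proj(M,F)$.

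By the Bonnet--Myers theorem, there is $\ell_0$ such that every geodesic segment of $F$-length at least $\ell_0$ contains conjugate points. Projectively equivalent metrics have the same conjugate points, since their exponential maps differ by a diffeomorphism of $T_xM\setminus\{0\}$ preserving each ray. So $f$ maps every geodesic segment of $F$-length at most $r_1$ to one of $F$-length at most $\ell_0$. Any two points are joined by a bounded number of such segments, which bounds $\diam(M,\alpha_f)$.

Let $\mu$ be the Liouville probability measure on $\{F=1\}$, and let $\gamma_y$ be the $F$-geodesic with initial vector $y$. Since $\mu$ is invariant under the geodesic flow,
$$c\int_M|df|\,dV\leq\int F(df(y))\,d\mu=\frac1{r_1}\int\!\!\int_0^{r_1}F\big(df(\dot\gamma_y(t))\big)\,dt\,d\mu\leq\frac{\ell_0}{r_1}.$$
This is the remaining bound.
\end{proof}

\section{A Special General $(\alpha,\beta)$-Metric}\label{secexample}

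The maps (\ref{beltrami}) show that alternative (b) of Theorem \ref{main1} is needed. We now use (\ref{SY1}) to show that the change of metric in alternative (a) is needed too.

\begin{example}
Let $SO(n)$ act on $S^n\subset\RR^{n+1}$, fixing the last coordinate. Let $\alpha$ be an invariant Riemannian metric of nonconstant curvature which is the round metric on the band $|x^{n+1}|<1/2$.

Choose a unit vector $\xi$ close to the north pole but different from it, and put $h(x)=\langle\xi,x\rangle$. The great sphere $\Sigma=\{h=0\}$ lies in the band and is not invariant. So for small $\nu>0$ the set $N=\{h^2\leq\nu\}$ lies in the band, and there are $f\in SO(n)$ and $x_0\in\Sigma$ with $f(x_0)\notin N$. On the band, $\beta:=dh$ satisfies
$$b_{i|j}=-h\,a_{ij},\qquad b^2=1-h^2.$$

Let $\chi$ be a smooth function on $\RR$ with $\chi=0$ on $(-\infty,1-\nu]$ and $\chi(1)=1$. Following \cite{YZ}, put
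$$\phi(b^2,s):=1+\varepsilon\Big\{\chi(b^2-s^2)+2s\int_0^s\chi'(b^2-t^2)\,dt\Big\}.$$
Both sides of (\ref{SY1}) equal $2\varepsilon\chi'(b^2-s^2)$. Also $\phi$ is even in $s$, and $\phi=1$ when $b^2\leq1-\nu$. For small $\varepsilon>0$ we get a reversible Finsler metric on $S^n$ by setting $F=\alpha\phi(b^2,\beta/\alpha)$ on the band and $F=\alpha$ outside $N$.

By Proposition 2.3(a) of \cite{SY}, $F$ is projectively equivalent to $\alpha$ off $\Sigma$, and so everywhere by continuity. Hence $SO(n)$ acts projectively on $(S^n,F)$. By Beltrami's theorem, $F$ is not of spherical type.

At $x_0$ we have $f^*F=\alpha\neq F$. So $f$ is not an isometry of $F$. Taking even parts, we see that it is not an isometry of $F-\theta$ for any $1$-form $\theta$. It is not affine either. Otherwise $F$ and $f^*F$ would be preserved by the same parallel translation, and since they agree at the poles, they would agree everywhere.
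\end{example}

\end{document}
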